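\documentclass[11pt,leqno]{article}
\usepackage[total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{CON}[THM]{Conjecture}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CLA}[THM]{Claim}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\tp}{top}
\newcommand{\step}[1]{\begin{center}#1\end{center}}

\begin{document}
\title{Edge coloring chordal graphs with large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
A graph with maximum degree $\D$ is neighborhood-overfull if the closed neighborhood of some vertex of degree $\D$ induces more than $\D\lfloor(\D+1)/2\rfloor$ edges. De Figueiredo, Meidanis and de Mello conjectured that a chordal graph has chromatic index $\D$ unless it is neighborhood-overfull. We prove this whenever $\D$ exceeds an absolute constant, with no condition on the order of the graph. It follows that the chromatic index of every chordal graph can be computed in polynomial time, which answers a question of Johnson from 1985.

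\section{Introduction}

Graphs are finite and simple, while multigraphs may have parallel edges. We write $\D(G)$ and $\chi'(G)$ for the maximum degree and the chromatic index of $G$, and $[p,q]$ for the set of integers from $p$ to $q$. A graph is \emph{chordal} if it has no induced cycle of length four or more.

By Vizing's theorem, $\chi'(G)$ is $\D(G)$ or $\D(G)+1$, and Holyer~\cite{Ho} proved that deciding between the two is NP-complete. Johnson~\cite{Jo} asked for the complexity of this problem on chordal graphs, and also on the subclasses of interval graphs and split graphs. Call $G$ \emph{neighborhood-overfull} if, for $\D=\D(G)$, the closed neighborhood of some vertex of degree $\D$ induces more than $\D\lfloor(\D+1)/2\rfloor$ edges. Then $\D$ matchings cannot cover these edges. The following conjecture says that chordal graphs have no other obstacle.

\begin{CON}[De Figueiredo, Meidanis and de Mello~\cite{FMM}]\label{con}
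A chordal graph $G$ has $\chi'(G)=\D(G)$ if and only if it is not neighborhood-overfull.
\end{CON}

The conjecture is known for graphs with a universal vertex~\cite{Pl}, for split graphs and interval graphs of odd maximum degree~\cite{CFK,FMM2}, and for split graphs that are interval or comparability graphs~\cite{Go}. It also holds when $\D$ is at least about twice the clique number; see~\cite{BGL}. For dense graphs there are general overfull criteria. Plantholt and Shan~\cite{PS} treated large graphs of even order $n$ and minimum degree at least $(1+\ve)n/2$. Chen, McDonald and Shan~\cite{CMS} needed this bound only for the maximum degree; see also~\cite{CFS}. The order of a chordal graph, however, can be arbitrarily large compared with $\D$. We prove the following.

\begin{THM}\label{main}
There exists $\D_0$ such that a chordal graph $G$ with $\D(G)\ge\D_0$ has $\chi'(G)=\D(G)$ if and only if it is not neighborhood-overfull.
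\end{THM}

\begin{COR}
The chromatic index of a chordal graph can be computed in polynomial time.
\end{COR}

Indeed, if $\D(G)<\D_0$, then $G$ has treewidth less than $\D_0$ and Bodlaender's algorithm~\cite{Bo} applies. Otherwise we count the edges in each closed neighborhood. We do not compute $\D_0$, and Conjecture~\ref{con} remains open below it. For large $\D$ the algorithm returns the value of $\chi'$ rather than a coloring.

The proof of Theorem~\ref{main} finds an almost complete subgraph near a leaf of the clique tree and colors it last. The tool for this is the next theorem, which says that parity is the only obstacle.

\begin{THM}\label{clique}
There exist $\ve>0$ and $\D_1$ such that the following holds for $\D\ge\D_1$. Let $2N-1\ge(1-\ve)\D$, and give each vertex $v$ of $K_{2N}$ a list $M(v)\subseteq[1,\D]$ of size $2N-1$. Suppose that every color belongs to an even number of lists and is absent from at most $\ve\D$ lists. Then $K_{2N}$ has a proper edge coloring in which the colors at each vertex $v$ are those of $M(v)$.
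\end{THM}

We prove Theorem~\ref{clique} by the method of Plantholt and Shan~\cite{PS}, which extends that of Vaughan~\cite{Va}: halve the vertex set, color inside the halves, complete the color classes along short alternating paths, and be left with a bipartite graph. A related extension theorem for complete graphs is due to Casselgren and Pham~\cite{CP}.

Section 2 introduces a stronger form of Theorem~\ref{main} that is suited to induction, and proves two adjacency lemmas. Section 3 proves this stronger form from Theorem~\ref{clique}, and Section 4 proves Theorem~\ref{clique}.

\section{Notation and preliminaries}

Throughout, colors come from $[1,\D]$ and $h=\lfloor\D/2\rfloor$. A vertex or a set of vertices \emph{sees} the colors on its edges and \emph{misses} the others. A set of edges is \emph{rainbow} if its colors are distinct. As usual, $a\ll b$ means that $a$ is sufficiently small in terms of $b$.

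\begin{THM}[H\"aggkvist and Janssen~\cite{HJ}]\label{HJ}
If each edge of $K_N$ has a list of at least $N$ colors, then $K_N$ has a proper edge coloring from these lists.
\end{THM}

\begin{THM}[Barber, K\"uhn, Lo, Osthus and Taylor~{\cite[Theorem 1.2]{BK}}]\label{BK}
Let $N$ be large, and consider a tripartite graph with parts of size $N$. If each vertex has equally many neighbors in the two other parts, and at least $0.97N$ in each, then the graph decomposes into triangles.
\end{THM}

The next statement is immediate from Hall's theorem.

\begin{LEM}\label{hall}
A bipartite graph with two parts of size $N$ and minimum degree at least $N/2$ has a perfect matching.
\end{LEM}

Every chordal graph has a \emph{clique tree}~\cite{Ga}. Its nodes are the maximal cliques, and the nodes containing any given vertex form a subtree. We root it and let $\tp(v)$ be the highest node containing $v$. If $uv$ is an edge, then one of $\tp(u),\tp(v)$ is equal to or below the other, and the lower one contains both $u$ and $v$. Also, two adjacent vertices outside a clique have nested neighborhoods in it, since there is no induced $4$-cycle.

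\subsection*{Systems and chains}

A \emph{system} is a chordal graph $G$ with a family of disjoint cliques, called \emph{teams}. Each team $Z$ has an integer \emph{quota} $\sigma(Z)\ge0$, and its vertices are \emph{members}. Edges inside a team are never colored and are not counted in degrees. Let $d(Z)$ be the sum of the degrees of the members of $Z$. We require:
\begin{enumerate}[(S1)]
\item All degrees are at most $\D$, members have degree at most $h-1$, and $d(Z)\le\min\{h+\sigma(Z),\D\}$ for every team $Z$.
\item No $\D+1$ non-members induce more than $\D\lfloor(\D+1)/2\rfloor$ edges.
\end{enumerate}
The number of \emph{repeats} at $Z$ is the number of colored edges at $Z$ minus the number of colors that $Z$ sees. A \emph{coloring} of a set of edges is a proper edge coloring with at most $\sigma(Z)$ repeats at each team $Z$. A restriction of a coloring is again a coloring.

\begin{THM}\label{sys}
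If $\D$ is sufficiently large, then in every system the edges not inside teams have a coloring.
\end{THM}

Theorem~\ref{main} is the case with no teams. Indeed, a set violating (S2) has average degree above $\D-1$, so it is a closed neighborhood.

Fix two colors $a,b$. \emph{Link} an $a$-edge and a $b$-edge at a vertex if both are incident with it. At each team that sees both colors although none of its members does, also link one $a$-edge with one $b$-edge. The edges colored $a$ or $b$ then form maximal linked sequences, the \emph{$(a,b)$-chains}. A chain is closed or has two \emph{ends}, each at a vertex seeing exactly one of $a,b$. To \emph{flip} a chain is to interchange its colors. Flipping any set of $(a,b)$-chains keeps the coloring proper and does not decrease the number of colors seen by a team. To \emph{dissolve} a team is to omit its extra links; we then check its quota separately.

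\subsection*{A minimal counterexample}

Choose $0<1/\D\ll\xi\ll\theta\ll\eta\ll1$. Until the end of Section 3, $G$ is a counterexample to Theorem~\ref{sys} with the fewest vertices, and $H$ is a spanning subgraph formed by a minimal uncolorable set of edges not inside teams. A vertex is \emph{light} if its degree in $H$ is at most $h$, and \emph{heavy} otherwise. All members are light. In the rest of this section, degrees and neighbors refer to $H$.

Let $e=ux\in E(H)$, and color $H-e$. Let $Z_0$ be the team of $x$, or $\{x\}$ with quota $0$ if $x$ is not a member. A \emph{guard} for $e$ at $x$ is a rainbow set $R$ of edges at $Z_0$ that contains all colored edges at $x$ and has $|R|\ge d(Z_0)-\sigma(Z_0)-1$. A guard exists, and for light $x$ we always take one with $|R|\le h-1$. Let $B$ be the set of colors not on $R$. As long as $R$ keeps its colors, any color of $B$ is permissible for $e$ at $Z_0$.

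Let $\alpha$ be a color missed by $u$. Since $e$ cannot be colored, $u$ sees all of $B$, and $R$ has an edge $e_\alpha$ colored $\alpha$. With $Z_0$ dissolved,
\begin{equation}\label{link}
\text{for each $\beta\in B$, the $(\alpha,\beta)$-chain from $u$ ends at $Z_0$ with the edge $e_\alpha$.}
\end{equation}
Otherwise we flip that chain and color $e$ with $\beta$. If the chain passes through $e_\alpha$ and continues at its member, the next edge replaces $e_\alpha$ in $R$.

The following lemma is a version of Vizing's fan argument.

\begin{LEM}\label{fan}
No edge of $H$ joins two light vertices. If $x$ is light, then each color of $B$ appears on an edge from $u$ to a heavy vertex. Consequently every heavy vertex has at least $h+1$ heavy neighbors.
\end{LEM}

\begin{proof}
Guards at two light ends exclude at most $2h-2$ colors, which gives the first statement. Now let $x$ be light, so $|B|\ge h+1$. Suppose that $g=uz$ has color $\beta\in B$ and $z$ is light.

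If $z\in Z_0$, let $R'$ be the set of edges at $z$. Then $e_\alpha\notin R'$, since otherwise replacing $e_\alpha$ by $g$ gives a guard without $\alpha$. If $z\notin Z_0$, let $Z$ be the team of $z$, or $\{z\}$, and let $R'$ be a rainbow set of edges at $Z$ that contains all edges at $z$ and has $d(Z)-\sigma(Z)\le|R'|\le h$.

Choose $\delta\in B$ not on $R'$ and dissolve the team of $z$. This is harmless for $(\alpha,\delta)$-flips, since $R'$ stays rainbow. Suppose $R'$ has an $\alpha$-edge. If the vertex of $Z$ (or $z$) on that edge sees $\delta$, replace the edge in $R'$ by the $\delta$-edge. Otherwise the edge ends an $(\alpha,\delta)$-chain, which by \eqref{link} is not the chain from $u$, and we flip it. Now $R'$ avoids $\alpha$. Color $g$ with $\alpha$ and $e$ with $\beta$, a contradiction.
\end{proof}

Call a clique \emph{big} if it has at least $(1-\eta)\D$ non-members. The next lemma is in the spirit of the recoloring arguments of Cao and Chen~\cite{CC}. Its last step follows the four-vertex Kierstead path argument; see~\cite{book}.

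\begin{LEM}\label{small}
Let $\mathcal S$ consist of a node of the clique tree and all nodes below it, and suppose that no node of $\mathcal S$ is big. Then the heavy vertices with tops in $\mathcal S$ induce a subgraph of $H$ whose components have fewer than $\xi\D$ vertices.
\end{LEM}

\begin{proof}
Suppose not. List these vertices with deeper tops first, followed by the other heavy vertices. Take the shortest initial segment that induces a component with at least $\xi\D$ vertices. Write this component as $W\cup\{y\}$, where $y$ is the last vertex. Let $U$ consist of $y$ and the later heavy vertices in $\tp(y)$.

Then $U$ is a clique of $G$ with $|U|<(1-\eta)\D$, and all heavy neighbors of $W\cup\{y\}$ lie in $W\cup U$. The components of $H[W]$ have fewer than $\xi\D$ vertices. So each $w\in W$ has at least $h-\xi\D$ neighbors in $U$, by Lemma~\ref{fan}, and at most $(1-\eta/2)\D$ heavy neighbors.

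If some vertex of $W$ has a light neighbor, call these two vertices $u$ and $x$. Otherwise put $u=y$, and let $x$ be a light neighbor of $y$ if there is one, and a neighbor in $W$ if not. Color $H-ux$ so that the numbers of colors seen by the teams have maximum sum. Define $Z_0,R,B,\alpha$ as above, and fix distinct $\beta,\beta'\in B$. The edges at $u$ and the edges of $R$ are \emph{protected}: we flip no chain containing one.

Dissolve $Z_0$ and every team with at most $\sigma(Z)-1000$ repeats. We will recolor using fewer than $1000$ colors, so their quotas remain satisfied. A \emph{unit} is an undissolved team, or a vertex in no such team. An undissolved team sees at most $h+1000$ colors. It sees each color at most twice, since otherwise a flip with a missed color would increase the sum.

No color $\delta$ is missed by nine heavy vertices $v$ with $uv$ colored in $B$. Otherwise one of them misses $\alpha$, possibly after the flip of an $(\alpha,\delta)$-chain with no protected edge. We could then give $ux$ the color of $uv$ and recolor $uv$ with $\alpha$. So these vertices miss at most $8\D$ colors in total. Let $V$ be the set of those in $U$. If $u\in W$, then $|V|\ge h-\xi\D$ by Lemma~\ref{fan}. If $u=y$, then each vertex of $W$ misses at least $\eta\D/2$ colors, and so $|V|\ge\eta\D/3$.

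\medskip\noindent\emph{Terminals.}
A \emph{simple terminal} at $t$ is an edge from $t$ to a unit $z$ that misses at least $\eta\D/4$ colors. A \emph{compound terminal} at $t$ is an edge $tw$ such that $w$ sends at least $\theta\D$ edges to a unit $z$ that misses the color of $tw$. In both cases $z$ is the unit of the terminal. We use only terminals that avoid $u$ and $Z_0$.

Discard from $W$ the vertices $u,x$ and the at most $1/\theta$ vertices that send $\theta\D$ edges to $Z_0$. One of the following holds for at least $\xi\D/4$ of the remaining vertices $w$.
\begin{enumerate}[(a)]
\item $w$ misses at least $\eta\D/4$ colors. Then its edges to $U$ are simple terminals at their ends in $U$.
\item $w$ has at least $\eta\D/4$ edges to light vertices, and fewer than $\theta\D$ to any one unit. Then $w$ has at least $\eta\D/5$ simple terminals. Also $u\in W$, so $w$ has at least $\eta\D/2$ neighbors in $V$.
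\item $w$ sends at least $\theta\D$ edges to a unit $z$. At most $\D-h-1$ colors are not on edges from $w$ to heavy vertices, and $z$ sees at least $\theta\D$ of these. Since $z$ misses at least $\D-h-1000$ colors, at least $\theta\D/2$ edges from $w$ to $U$ are compound terminals at their ends in $U$.
\end{enumerate}
In cases (a) and (c), $\Omega(\D)$ vertices of $U$ have $\Omega(\D)$ terminals each, and all but $8\D$ of the edges of $G$ joining them to $V$ belong to $H$. So in every case there are $\Omega(\D^2)$ edges $vt$ with $v\in V$ such that $t$ has $\Omega(\D)$ terminals, all of the kind given by that case.

Choose independent uniformly random colors $\gamma,\gamma_1,\dots,\gamma_{120}$, together with $224$ \emph{$\delta$-colors} and $224$ \emph{$\delta'$-colors}. Call such a pair $(v,t)$ \emph{suitable} if the following hold.
\begin{itemize}
\item The edge $vt$ has color $\gamma$.
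\item The edges at $t$ colored $\gamma_1,\dots,\gamma_{120}$ are terminals with distinct units, and these units miss all $\delta$-colors.
\item For each compound terminal $tw$ among them, every $\delta'$-color appears on an edge from $w$ to a member of its unit that sees no other $\delta'$-color.
\end{itemize}
The conditions on the $\gamma_1$-edge alone hold with probability at least a constant $p>0$, which in case (b) depends only on $\eta$. In case (c) we use that at least $\theta\D/2$ neighbors of $w$ in the unit have degree at most $2/\theta$, by (S1). By Jensen's inequality, the conditions on all $120$ edges hold with probability at least $p^{120}$. Two units coincide with probability at most $120^2\theta$ in case (b), and $O(1/\D)$ otherwise.

Hence some choice of distinct colors, different from $\alpha,\beta,\beta'$, gives $\Omega(\D)$ suitable pairs. Each vertex or unit is involved in $O(1)$ of them. Select $100$ suitable pairs such that the vertices and units involved are disjoint and avoid $u$ and $Z_0$, and the edges $uv$ have none of the colors named so far. Protect their edges $vt$ and their terminals.

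\medskip\noindent\emph{Clearing colors.}
Consider the $224$ colors $\alpha,\beta,\beta',\gamma,\gamma_1,\dots,\gamma_{120}$ and those of the $100$ edges $uv$. Give each such color $c$ its own $\delta$-color $\delta_c$ and $\delta'$-color $\delta'_c$. For all selected terminals not colored $c$, we try to \emph{clear} $c$ as follows.

First flip all $(c,\delta_c)$-chains ending at their units, which then miss $c$. In the compound case, next flip the $(c,\delta'_c)$-chains that end with the $\delta'_c$-edges from $w$ to $z$, which puts $c$ on these edges. The attempt is abandoned for a terminal if one of its chains has a protected edge. Attempts for different $c$ use disjoint colors.

Since a chain has two ends, at most $416$ attempts fail for each of $\gamma,\gamma_1,\dots,\gamma_{120}$, and at most $16$ for each of the other $103$ colors. There are $100\binom{120}2=714000$ ways to choose a selected pair and two of its terminals. In fewer than $300000$ of them, one of the two terminals fails for the color of the other, or for a color outside $\{\gamma_1,\dots,\gamma_{120}\}$. After renumbering, there are therefore $50$ pairs whose first two terminals are cleared of all colors of $\Gamma$ except their own. Here $\Gamma$ consists of $\alpha,\beta,\beta',\gamma,\gamma_1,\gamma_2$ and the colors of the $100$ edges $uv$.

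Delete these $100$ terminals and, in the compound case, the $\Gamma$-colored edges from $w$ to $z$. Dissolve their units. We claim that the deleted edges can be restored after any flips within $\Gamma$. Each $t$ still misses two colors of $\Gamma$, and we give these to its two terminals.
\begin{itemize}
\item The far end of a simple terminal has no other $\Gamma$-edge. Its unit saw exactly one color of $\Gamma$ and again sees at least one.
\item For a compound terminal $tw$, originally colored $\gamma_i$, give the other colors of $\Gamma$ to the deleted edges from $w$ to $z$. Their ends have no other $\Gamma$-edges, and $z$ sees at least $|\Gamma|-1$ colors of $\Gamma$. This suffices, because the clearing did not decrease the number of colors other than $\gamma_i$ seen by $z$. Indeed, of $\gamma_i,\delta_{\gamma_i},\delta'_{\gamma_i}$, the unit originally saw only the last, and its edge to $w$ with that color lies on a chain through the protected edge $tw$.
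\end{itemize}
In particular, \eqref{link} holds in the smaller graph for $\beta\in B\cap\Gamma$.

\medskip\noindent\emph{The contradiction.}
Now protect only $R$ and the edges at $u$. Each of the $50$ vertices $t$ misses $\gamma_1$ and $\gamma_2$. Flip the chains ending at these vertices for the color pairs $(\gamma_1,\beta)$, $(\beta,\gamma)$, $(\gamma,\alpha)$, $(\gamma_2,\beta')$ in turn. In each round, drop the at most eight vertices whose chains have a protected edge. For a surviving pair, $vt$ has color $\beta$, and $t$ misses $\alpha$ and $\beta'$.

Let $\beta_1$ be the color of $uv$. By \eqref{link}, no $(\alpha,\beta_1)$-, $(\alpha,\beta')$- or $(\alpha,\beta)$-chain ending at $t$ has a protected edge. Flip chains of the first two kinds in turn, if necessary, so that $t$ misses $\alpha$ and $\beta_1$. Then flip the third, so that $vt$ has color $\alpha$. The $(\alpha,\beta_1)$-chain from $u$ now ends at $t$, contrary to \eqref{link}.
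\end{proof}

\section{Proof of Theorem~\ref{main}}

We prove Theorem~\ref{sys} by coloring a set of edges that contains $E(H)$. Neighbors now refer to $G$, except that \emph{heavy neighbors} are taken in $H$.

\step{Step 1: Finding an almost complete subgraph}

By Lemmas~\ref{fan} and~\ref{small}, there is a big maximal clique $K$. It contains no member, and each of its vertices has at most $\eta\D+1$ neighbors outside it. Hence
\begin{equation}\label{few}
\text{at most $3\eta\D$ vertices outside $K$ have at least $0.4\D$ neighbors in $K$.}
\end{equation}
Let $C$ be the set of vertices with at least $0.6\D$ neighbors in $K$. An edge $K_1K_2$ of the clique tree is \emph{thick} if $|K_1\cap K_2|\ge\D/2$ and $|K_1\cap K_2\cap C|\ge h$. Let $\mathcal T$ be the set of nodes reachable from $K$ along thick edges, and let $K^*$ be the highest of them. Each node of $\mathcal T$ has at least $\D/2+1$ vertices, at least $h$ of them in $C$. So it contains no member, and it has at least $h-3\eta\D$ vertices of $K$.

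Choose $K$ so that $K^*$ is as deep as possible. The nodes below $K^*$ that are not in $\mathcal T$ form subtrees, called \emph{branches}. No branch contains a big clique $K'$. Otherwise $K^*$ would also belong to the set $\mathcal T$ defined for $K'$, and so would have at least $h-3\eta\D$ vertices from each of $K$ and $K'$. The degree bound would give $K\cap K'\ne\emptyset$ and then $|K\cap K'|\ge(1-2\eta)\D-1$, so $K'\in\mathcal T$.

Let $S_1$ be the union of the nodes of $\mathcal T$; it contains $C$. Obtain $S$ by adding all heavy vertices with tops in branches. The other vertices with tops in branches are light, and we call them \emph{outer}. Let $U$ be the intersection of $K^*$ with its parent, or $U=\emptyset$ if $K^*$ is the root. Put $Y=S\setminus C$ and $n=|S|$.

By Lemmas~\ref{fan} and~\ref{small} and by \eqref{few}, every vertex of $S$ has at least $\D/2$ neighbors in $S$ and at least $0.49\D$ in $K$. Thus $|S\setminus K|\le3\eta\D$. Every vertex of $Y$ has at least $0.399\D$ non-neighbors in $K$.

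A vertex of $S$ is \emph{thin} if it has fewer than $h$ neighbors in $C$. Thin vertices lie in $S\setminus S_1$. We are in \textbf{Case A} if there is no thin vertex, and in \textbf{Case B} otherwise.

For $w\in S\setminus S_1$, let $p(w)$ be a heavy vertex whose top is at or below $\tp(w)$ and is as deep as possible. The at least $h+1$ heavy neighbors of $p(w)$ lie in the clique $\tp(p(w))$. The neighbors of $p(w)$ in $C$ lie in $\tp(w)$ and in every node above it in its branch.

\step{Step 2: Counting slots}

Give each $v\in S$ exactly $\D-d_{G[S]}(v)\le h$ \emph{slots}. Let $b$ and $f$ be the numbers of slots at $U$ and at $S\setminus U$, respectively.

\begin{CLA}\label{count}
\begin{enumerate}[(i)]
\item $f\ge b$ or $f\ge\D$.
\item $b+f\ge\D$, unless $n=\D+1$ is even and $S=S_1$.
\item In Case B, $|Y\setminus U|\ge3$ or $f\ge1.19\D$.
\end{enumerate}
\end{CLA}

\begin{proof}
Put $j=\D+1-n$ and $s=|U|$. A vertex with $k$ non-neighbors in $S$ has $j+k$ slots. If $m$ non-edges join $U$ to $S\setminus U$ and $m'$ lie inside $S\setminus U$, then
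\[
b=js+m,\qquad f=j(n-s)+m+2m'.
\]
If $j=-i<0$, every vertex has at least $i$ non-neighbors. Those of the vertices in $K\cap K^*$ lie outside $K\cup K^*$, so
\begin{equation}\label{neg}
\text{the vertices of $S\setminus(K\cup K^*)$ have at least $0.49i\D$ slots.}
\end{equation}

(i) Let $j\ge0$. Since the edge above $K^*$ is not thick, $s<\D/2$ or $s\le h-1+|Y\cap U|$. In particular $n-s\ge0.49\D$. Also $m\ge0.399\D|Y\cap U|$. Thus $f\ge\D$ if $j+|Y\cap U|\ge3$. Otherwise $j=0$; or $j=1$ and $s\le h$; or $j=2$ and $s<\D/2$. In each case $f-b\ge j(n-2s)\ge0$.

Let $j=-i<0$. If $i\ge3$, use \eqref{neg}. Otherwise count the non-edges at $K^*\setminus U$ to get $f-b\ge i(2|K^*|-n)+2m''$, where $m''$ is the number of non-edges inside $S\setminus K^*$. As $2|K^*|\ge\D+2$, we are done unless $i=2$, $\D=2h$ and $|K^*|=h+1$. In that case a thick edge at $K^*$ gives a vertex of $S\setminus K^*$ with $h$ neighbors in $K^*$. It cannot be adjacent to the other $h+1$ vertices of $S\setminus K^*$. So $m''\ge1$ and $f\ge b$.

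(ii) If $j\ge1$, then $b+f\ge jn\ge\D$. If $j=-i\le-2$, then $S\setminus K$ has at least $i(|K|-3\eta\D)\ge\D$ slots. If $j=-1$, the complement of $G[S]$ has no isolated vertex and no induced $2K_2$. It is therefore connected, and $b+f\ge2(n-1)-n=\D$.

Let $j=0$. If $n$ is odd, use (S2). If $w\in S\setminus S_1$, then $p(w)$ has a neighbor in $Y$, since the edge above its branch is not thick. So $|Y|\ge2$ and $b+f\ge4\cdot0.399\D$.

(iii) If $w$ is thin, then so is $p(w)$. Hence $p(w)$ forms a triangle with two more vertices of $Y$. We may assume that one of them lies in $U$. Their neighborhoods in $K$ are nested, so at least $0.399\D$ vertices of $K$ are adjacent to none of the three. These vertices lie outside $U$ and have at least $j+3$ slots each. Together with \eqref{neg} when $j<0$, this gives $f\ge1.19\D$.
\end{proof}

\step{Step 3: An auxiliary multigraph}

Let $G^+$ be the graph induced by the vertices whose tops are not at or below $K^*$. It meets $S$ exactly in $U$. We regard the following edges as slots: the edges from $U$ to the rest of $G^+$, the edges of $H$ from $S$ to outer non-members, and the edges of $G$ from $S$ to outer members. The remaining slots become pendant edges to new vertices. By Lemma~\ref{fan}, every edge of $H$ is a slot or lies in $G^+$ or $G[S]$.

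A \emph{bin} will be a set of at most $h$ slots that is required to be rainbow. The slots at each new vertex and at each outer non-member form a bin. A team that has an outer member consists of outer vertices. If such a team has at most $h$ slots, they form a bin.

Otherwise list its members with higher tops first, and take the shortest initial segment $z_1,\dots,z_k$ with at least $h$ slots. Then $k\ge2$. The slots of each later member form a bin. It suffices to color the segment properly with at least $h$ colors. There are two possibilities.

Suppose that all neighbors of $z_k$ in $S$ lie in $\tp(z_k)$, so they are adjacent to $z_1$. Form a bin $P$ of exactly $h$ slots, containing all slots of $z_1,\dots,z_{k-1}$. Let the remaining slots of $z_k$ form a bin $Q$. If $P$ and $Q$ are rainbow, a conflict at $z_k$ can be repaired at the very end. When a slot of $z_k$ in $P$ has the color of a slot $z_kv\in Q$, interchange the colors of $z_kv$ and $z_1v$. If the new color of $z_kv$ appears on another slot $z_kv'\in Q$, interchange at $v'$, and so on. As both bins are rainbow, these sequences terminate and are disjoint. Afterwards $z_1$ and $z_k$ are properly colored, and neither the team nor any vertex of $S$ has changed its set of colors.

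Suppose instead that $z_k$ has a neighbor $w\in S$ with $\tp(w)$ strictly below $\tp(z_k)$. The neighbors of $p(w)$ in $C$ are then adjacent to all of $z_1,\dots,z_k$. So these members have at least $0.49\D$ neighbors in $K$ each, $k=2$, and $p(w)$ is thin. At most $h-1$ heavy neighbors of $p(w)$ lie in $\tp(w)$, because they are adjacent to $z_k$. Hence $|Y\setminus U|\ge3$. We call $\{z_1,z_2\}$ a \emph{stiff pair}, and keep it as a team whose quota is its number of slots minus $h$. Stiff pairs occur only in Case B.

Let $G'$ consist of the edges of $G^+$ not inside $U$ or a team, all slots, and, in Case B, the edges of $G[Y]$. The ends outside $S$ of the slots in each bin are identified to one vertex, which we also call a bin. The teams of $G'$ are those of $G^+$ and the stiff pairs. In Case A with $b<2h$, we also make $U$ a team with quota $\max\{0,b-h\}$. We do not impose (S1) on $G'$.

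A slot at $S\setminus U$ is \emph{flexible} if it belongs to a bin. The other edges of $G'$ at $S\setminus U$ are \emph{fixed}. In Case A there are none. In Case B, by \eqref{few}, each vertex of $S\setminus U$ has at most $3\eta\D$ fixed edges, and each vertex of $Y\setminus U$ has at least $0.399\D$ flexible slots. So by Claim~\ref{count}(iii) there are at least $1.19\D$ flexible slots in Case B.

We now color all edges of $G'$ except the flexible slots. Let $b_1$ be the number of slots in $G^+$. If $b_1<2h$ and no vertex of $U$ has $h$ of them, make $U$ a team of $G^+$ with quota $\max\{0,b_1-h\}$. In either case $G^+$ is a system smaller than $G$, so we can color it. We discard any colors on edges inside $U$. If $b_1<2h$, the $b_1$ slots receive at least $\min\{b_1,h\}$ colors.

Color the other slots at $U$ greedily, using a new color as long as the slots at $U$ have fewer than $h$ colors. At most $h-1$ colors are excluded at each end of such a slot. Next color the remaining edges of $G[Y]$ and the fixed edges greedily, in Case B. Inside $U$ this is possible because no vertex of $U$ is thin, so at most $2(\D-h-1)<\D$ colors are excluded. A fixed edge has at least $0.49\D$ choices. Let $Y_0$ consist of three vertices of $Y\setminus U$, or of all of them if there are fewer. We give the fixed edges at $Y_0$ pairwise distinct colors.

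\step{Step 4: Correcting the parities}

In a coloring of $G'$, a color is \emph{wrong} if an odd number of vertices of $S$ miss it. Equivalently, its number of slots is not congruent to $n$ modulo $2$. The number of wrong colors is even, since the vertices of $S$ miss in total twice as many colors as there are edges of $G[S]$ outside $G'$.

To \emph{detach} a flexible slot is to put it in a new bin of its own. We first find a coloring with no wrong color in which all flexible slots are detached. In Step 5 we attach them again.

In Case A, consider a coloring with some slots detached, and let $X$ be its set of wrong colors. Call the coloring \emph{blocked} if $|X|\ge2$ and there is a rainbow set $D$ of slots with the following properties.
\begin{itemize}
\item $D$ is empty, or lies at one vertex of $S\setminus U$, or lies in one of the original bins.
\item The flexible slots outside $D$ are rainbow, and their set $O$ of colors avoids $X$.
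\item If $D\ne\emptyset$, all colors of $O\cup X$ appear on $D$.
\end{itemize}

\begin{CLA}\label{block}
No coloring is blocked.
\end{CLA}

\begin{proof}
A blocked coloring has $f\le\D-2$. So $b\le f$ by Claim~\ref{count}(i), and $U$ is a team of $G'$. Let $o$ be the number of colors on an odd number of slots at $U$. These slots have at least $\min\{b,h\}$ colors, so $o\ge\min\{b,2h-b\}$ and
\begin{equation}\label{of}
o+f\ge\min\{b+f,\,2h\}.
\end{equation}

Let $D=\emptyset$. If $n$ is even, the colors of $O\cup X$ are counted by $o$, so $b\ge f+2$. If $n$ is odd, they are not counted, so $o+f\le\D-2$. This contradicts \eqref{of} and Claim~\ref{count}(ii).

Let $D\ne\emptyset$. Let $F_1$ and $F_2$ be the sets of colors on its slots at $S\setminus U$ and at $U$, respectively. Put $a_i=|F_i\cap(O\cup X)|$. Then $f=|F_1|+|O|\le|F_1|+a_1+a_2-2$.

If $n$ is odd, then the slots at $U$ carry every color not on $D$, every color of $F_1\cap(O\cup X)$, and every color of $F_2$. Thus $b\ge\D-|D|+a_1+a_2\ge f+2$, a contradiction.

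If $n$ is even, then $o=|F_1|-a_1+a_2$, and so $o+f\le2|D|-2$. By \eqref{of}, we get $b+f<2|D|\le\D$. Claim~\ref{count}(ii) now gives $n=\D+1$ and $S=S_1$. The ends of $D$ in $S$ then form a clique, since each branch meets $S$ in a clique. The slots at these ends correspond to distinct non-edges of $G[S]$. As $b+f$ is twice the number of non-edges, $b+f\ge2|D|$, a contradiction.
\end{proof}

Detach all flexible slots. In Case A, call them all \emph{active}, and let the palette be $[1,\D]$.

In Case B, let $L$ be the set of colors on the fixed edges at $Y_0$, so $|L|\le9\eta\D$. If $|Y_0|=3$, color the flexible slots not at $Y_0$ arbitrarily and properly. Each color of $L$ is missed by a vertex of $Y_0$, so we can correct its parity with one slot there. If $|Y_0|<3$, then the vertices of $S\setminus(U\cup Y_0)$ have no fixed edges and have at least $0.19\D$ slots. We correct the colors of $L$ with these slots. In either situation, call the slots still uncolored active, and let the palette be $[1,\D]\setminus L$. There are at least $1.18\D$ active slots.

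Color the active slots properly from the palette so that the set $X$ of wrong colors is smallest. Suppose that $\alpha,\beta\in X$ are distinct, and consider the vertices with active slots. Each sees either all wrong colors or none, since otherwise recoloring one slot corrects two colors. Call it \emph{full} if it sees all. The same dichotomy holds in every coloring with $|X|$ wrong colors.

Suppose that a vertex that is not full has an active slot colored $c$. Recoloring this slot with $\alpha$ makes $c$ and $\beta$ wrong. So every full vertex sees $c$, and no other vertex that is not full sees $c$. Similarly, if a full vertex misses a palette color $c$, then recoloring its $\alpha$-slot with $c$ shows that every other full vertex sees $c$.

In Case A, two full vertices would miss a common color, so there is at most one. The coloring is then blocked, contrary to Claim~\ref{block}. In Case B, there are at most two full vertices, and if there are two, they share at most $|L|$ palette colors. So there are at most $\D+|L|$ active slots, a contradiction. Hence $X=\emptyset$.

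\step{Step 5: Attaching the slots}

Take a coloring with no wrong color and with as few detached slots as possible. Suppose that a slot $e$ at $v_0$ is detached from its bin $z_0$. Let $\alpha$ be the color of $e$; then $z_0$ sees $\alpha$. Let $F$ and $B$ be the sets of colors seen and missed by $z_0$. Thus $|F|\le h-1$ and $|B|\ge h+1$.

A chain is \emph{odd} if exactly one of its ends is in $S$, and \emph{even} otherwise. For each pair of colors, the number of odd chains is even. Flipping a set of chains that contains an even number of odd ones creates no wrong color.

For $\delta\in B$, let $C_e$ be the $(\alpha,\delta)$-chain containing $e$, and let $C_0$ be the one ending at $z_0$. If we could flip exactly one of them without creating a wrong color, then we could attach $e$. Hence
\begin{equation}\label{stuck}
\text{either $C_e=C_0$, or $C_e$ and $C_0$ are the only odd $(\alpha,\delta)$-chains.}
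\end{equation}
Let $B'$ be the set of colors in $B$ that $v_0$ misses. For $\delta\in B'$ we have $C_e=\{e\}$, so the second alternative holds.

Let $z\ne z_0$ be a bin that does not contain $e$. By \eqref{stuck}, an $(\alpha,\delta)$-chain ending at $z$ is neither $C_e$ nor $C_0$. We may flip it, together with another odd chain if it is odd. This leaves $\alpha$, $B$ and $B'$ unchanged. If $\delta\in B'$, the chain is even, so the colors seen by the vertices of $S\setminus U$ do not change.

The bin $z$ misses at least two colors of $B\cup\{\alpha\}$. By such flips we can therefore make $z$ miss $\alpha$, and then any prescribed color of $B$, while avoiding another prescribed color of $B$ in all the flips. We call this \emph{steering} $z$. Steering does not change which colors of $B'$ a vertex of $S\setminus U$ sees.

Call $v\in S\setminus U$ \emph{good} if it misses a color of $B'$, and \emph{bad} otherwise. A flexible slot other than $e$ is \emph{usable} if it is at a good vertex and is not attached to $z_0$. The next claim applies to every coloring with no wrong color and the same $e$, $\alpha$, $B$ and detached slots.

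\begin{CLA}\label{use}
\begin{enumerate}[(i)]
\item No flexible slot at $v_0$ has a color in $B$.
\item No usable slot has a color in $B\cup\{\alpha\}$.
\item The usable slots are rainbow.
\end{enumerate}
\end{CLA}

\begin{proof}
(i) If $g=v_0z$ has color $\gamma\in B$, steer $z$ to miss $\alpha$. Then $\{e,g\}$ is an even $(\alpha,\gamma)$-chain different from $C_0$, contrary to \eqref{stuck}.

(ii) Suppose that $g=vz$ is usable with a color in $B\cup\{\alpha\}$, and let $v$ miss $\delta\in B'$. Steer $z$ to miss $\delta$. If $g$ now has a color $\gamma\ne\alpha$, steer $z$ to miss $\alpha$ without using $\delta$, and then flip the $(\alpha,\gamma)$-chain at $z$ as above. Now $g$ has color $\alpha$, and both its ends miss $\delta$. So $\{g\}$ is a third odd $(\alpha,\delta)$-chain, contrary to \eqref{stuck}.

(iii) By (i) and (ii), $|B\setminus B'|\le3\eta\D$, and a good vertex sees at most $3\eta\D$ colors of $B$. Suppose that usable slots $g=vz$ and $g'=v'z'$ have the same color. Choose distinct $\beta,\beta',\delta\in B'$ missed by both $v$ and $v'$. Steer $z$ to miss $\beta$, and then steer $z'$ to miss $\beta'$ without using $\beta$. The situation is now symmetric in $g$ and $g'$.

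If $v_0\in\{v,v'\}$, assume that $v'=v_0$. Otherwise assume that $v'$ is not an end of the $(\alpha,\delta)$-chain $C_0$. If then $v'$ sees $\alpha$, flip its $(\alpha,\delta)$-chain, which is even. Next, if $z'$ sees $\alpha$, flip its $(\alpha,\beta')$-chain, which is also even. Recolor $g'$ with $\alpha$, and recolor $g$ and $e$ with $\beta$. The result is proper, has no wrong color, and allows $e$ to be attached, a contradiction.
\end{proof}

In Case A we have $B'=B$ by (i), and every vertex of $S\setminus U$ is good, since it has at most $h$ slots. Recolor $e$ with a color of $B$ and attach it. By Claim~\ref{use} the resulting coloring is blocked, with $D$ the set of slots attached to $z_0$. This contradicts Claim~\ref{block}.

Consider Case B. Let $F^*$ be obtained from $F$ by removing $\alpha$ and the colors on the fixed edges at $v_0$. The \emph{witnesses} of $c\in F^*$ are the following:
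\begin{itemize}
\item the bad vertices that miss $c$;
\item the usable slot colored $c$, if there is one;
\item the $c$-edge at $z_0$, if it is a flexible slot at a good vertex.
\end{itemize}
A bad vertex has at most $h$ slots. It misses at least $0.49\D$ colors, none in $B'$, so it is a witness for at least $0.48\D$ colors. All but $7\eta\D$ of the flexible slots at good vertices are witnesses. Hence the total number of witnesses, over all colors, exceeds $1.1\D>2|F|$. So some $c\in F^*$ has three witnesses, and at least one of them is a bad vertex.

Choose $\beta\in B'$ missed by the ends in $S$ of the slots among these three. If one of them is a usable slot, steer its bin to miss $\beta$. Now each of these slots is an odd $(\beta,c)$-chain by itself, and each bad witness is an end of a $(\beta,c)$-chain. The chain ending at $z_0$ accounts for at most one of the three witnesses, and at least one of the other two is a bad vertex. If the chain of such a bad vertex is even, flip it. Otherwise flip the two odd chains of these two witnesses.

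No color becomes wrong, and $z_0$ is unchanged. A previously bad vertex $v$ now misses $\beta$. The vertex $v_0$ still misses $\beta$, by Claim~\ref{use}(i) and the choice of $F^*$. So $v$ is good. It still has flexible slots with colors in $B$, contrary to Claim~\ref{use}(ii).

Therefore $G'$ has a coloring with no wrong color and no detached slot.

\step{Step 6: Coloring $G[S]$}

Let $m_c$ be the number of vertices of $S$ that miss $c$. Among the colorings just obtained, take one minimizing $\sum_c m_c^2$. Suppose that $m_a\ge m_{a'}+4$. Then there is an $(a,a')$-chain whose two ends are vertices of $S$ missing $a$, or there are two odd chains whose ends in $S$ miss $a$. Flipping decreases the sum. So the numbers $m_c$ differ by at most two. Their average is at least $|K|(|K|-1)/\D$, so each color is seen by at most $6\eta\D$ vertices of $S$.

In Case A, color $G[Y]$ greedily. No vertex is thin, so at most $2(\D-h-1)<\D$ colors are excluded for each edge. In both cases, next color the other edges inside $S\setminus K$ greedily. One end of such an edge misses at least $0.6\D$ colors and the other at least $0.49\D$.

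Now take the vertices of $S\setminus K$ in turn, followed by one vertex of $K$ if $|K|$ is odd. At each of them, match the missed colors to the uncolored edges by Lemma~\ref{hall}. This is possible because each remaining vertex of $K$ sees at most $10\eta\D$ colors, and each color is seen by at most $10\eta\D$ of them.

Coloring an edge inside $S$ preserves the parity of every $m_c$. So Theorem~\ref{clique} applies to the remaining clique, with the missed colors as lists. After the repairs described in Step 3, we have a coloring of $H$. This contradiction proves Theorem~\ref{sys}, and with it Theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{clique}}

Choose $0<1/\D\ll\ve\ll\ve_1\ll\ve_2\ll\ve_3\ll1$, and split the vertices into sets $A$ and $B$ of size $N$. Edges between $A$ and $B$ are \emph{cross} edges, and the others are \emph{inner}. When an edge is colored, we remove its color from the lists of its ends. When it is uncolored, we return the color. Thus $|M(v)|$ always equals the number of uncolored edges at $v$, and each color stays in an even number of lists. A color is \emph{balanced} if it is in equally many lists in $A$ and in $B$.

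We first balance all colors. We then use up about $N$ colors on most of the inner edges, and a few more colors on the remaining inner edges. What is left is bipartite. Here Theorem~\ref{BK} takes the place of K\"onig's theorem in~\cite{PS}.

\step{Step 1: Balancing the colors}

The imbalance of a color is even and at most $\ve\D$. Correct it by giving this color to a matching inside the side with more occurrences. Choose these edges greedily, avoiding the at most $\sqrt\ve\,\D$ vertices that already have $\sqrt\ve\,\D$ colored edges. Afterwards all colors are balanced, each list omits at most $\ve_1\D$ colors, and each color is omitted from at most $\ve_1\D$ lists.

\step{Step 2: Coloring the inner edges and completing the color classes}

Take a set $P_1$ of $N+\lceil2\ve_1\D\rceil$ colors. By Theorem~\ref{HJ}, color all uncolored inner edges from $P_1$, respecting the lists. Each list now contains at most $4\ve_1\D$ colors of $P_1$. So at most $\ve_2\D$ colors of $P_1$ remain in more than $\ve_2\D$ lists. Remove these colors from $P_1$, and uncolor the edges that they received in this step. Let $R$ denote the graph of uncolored inner edges.

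For each $c\in P_1$, pair up the vertices whose lists contain $c$.
\begin{itemize}
\item For a pair $a,a'\in A$, choose a $c$-edge $b_1b_2$ inside $B$ such that $ab_1$ and $a'b_2$ are uncolored. Give these two edges color $c$, and uncolor $b_1b_2$. Treat pairs in $B$ symmetrically.
\item For a pair $a\in A$, $b\in B$, choose a $c$-edge $b_1b_2$ inside $B$ with $ab_1$ uncolored. Color $ab_1$ with $c$, uncolor $b_1b_2$, and treat $b_2,b$ as a pair in $B$.
\end{itemize}
We uncolor an edge only if both its ends have degree less than $\ve_3\D$ in $R$.

These choices are possible. Each pair adds at most two edges to $R$, so $R$ always has at most $\ve_2\D^2$ edges. Hence at most $\ve_3\D$ vertices reach the degree limit. Each vertex has at most $4\ve_1\D+\ve_3\D+1\le2\ve_3\D$ colored cross edges. Each side retains at least $N/3$ edges colored $c$, and at most $5\ve_3\D$ of them are excluded. At the end, no list contains a color of $P_1$.

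\step{Step 3: Coloring $R$}

All remaining colors are balanced, so the uncolored degrees in $A$ and in $B$ have the same sum. Hence $R[A]$ and $R[B]$ have equally many edges, and we pair these edges arbitrarily.

Take a set $P_2$ of $\lceil10\ve_3\D\rceil$ colors outside $P_1$. Greedily give both edges of each pair the same color from $P_2$, using no color for more than $\lceil\ve_3\D\rceil$ pairs. The four ends exclude at most $5\ve_3\D$ colors, and the limit excludes at most $\ve_3\D$ more.

Each color of $P_2$ remains balanced and lies in at least $N-3\ve_3\D$ lists on each side. For each of these colors in turn, Lemma~\ref{hall} gives a perfect matching of uncolored cross edges on the vertices whose lists contain it. Indeed, each vertex has at most $13\ve_3\D$ colored cross edges throughout. Color this matching with that color.

\step{Step 4: Coloring the remaining cross edges}

Let $P_3$ be the set of colors outside $P_1\cup P_2$, and put $D=N-|P_3|$. Then $0\le D\le11\ve_3\D$. The colors of $P_3$ are balanced, and only cross edges are uncolored. Each list omits at most $\ve_1\D$ colors of $P_3$, and each such color is omitted from at most $\ve_1\D$ lists.

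Choose $D$ vertices on each side. For each in turn, match its list to its uncolored edges by Lemma~\ref{hall}, color these edges, and delete the vertex. Let $A'$ and $B'$ be the remaining sets, so $|A'|=|B'|=|P_3|$.

Form a tripartite graph on $A'$, $B'$ and $P_3$ from the uncolored edges and the pairs $vc$ with $c\in M(v)$. Every vertex has equally many neighbors in the two other parts, because list sizes equal degrees and the colors are balanced. This number is at least $|P_3|-\ve_1\D-2D\ge0.97|P_3|$. By Theorem~\ref{BK}, the graph decomposes into triangles. Giving $ab$ the color $c$ for each triangle $abc$ completes the coloring. \qed

\end{document}
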